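\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem*{key}{Key Words}
\newtheorem*{msc}{Mathematics Subject Classification (2020)}
\numberwithin{equation}{section}

\def\R{\mathrm{Re}\,}
\def\I{\mathrm{Im}\,}
\def\HH{\mathbb H}
\def\E{\mathbb E}
\def\CC{\mathcal C}
\def\A{\mathsf a}
\def\hgt{\mathrm{ht}}
\def\Ad{\mathrm{Ad}}

\title{On the Zeros of Hecke's Dirichlet Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet series of cusp forms for the non-arithmetic Hecke groups and, more generally, for non-arithmetic Fuchsian groups with a modular embedding. For the modular group, almost all zeros of such a series are expected to lie on the critical line, even without an Euler product. We prove that in the non-arithmetic case a positive proportion of the zeros lie off the line. We also show that the frequency of zeros in $\R s>\sigma$ has exact order $(\sigma-1/2)^{-1}$ as $\sigma\to1/2$.
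\end{abstract}

\begin{key}
Hecke groups, zeros, Jensen function, modular embeddings, horocycles.
\end{key}

\begin{msc}
11M41, 11F66, 11F30, 37A17.
\end{msc}

\section{Introduction}

Let $0<\lambda<2$ and $k>0$. Suppose that a nonzero Dirichlet series $L(s)=\sum a(n)n^{-s}$ converges somewhere, continues to an entire function of finite order, and satisfies
$$
\Big(\frac{\lambda}{2\pi}\Big)^{s}\Gamma\Big(s+\frac{k-1}2\Big)L(s)=\pm\Big(\frac{\lambda}{2\pi}\Big)^{1-s}\Gamma\Big(1-s+\frac{k-1}2\Big)L(1-s).
$$
Hecke \cite{H1} proved that $\lambda=2\cos(\pi/q)$ for an integer $q\ge3$, and that
\begin{equation}\label{f}
f(z)=\sum_{n\ge1}a(n)n^{(k-1)/2}e(nz/\lambda),\qquad e(z)=e^{2\pi iz},
\end{equation}
is a cusp form for the group $G_q$ generated by $z\mapsto z+\lambda$ and $z\mapsto-1/z$. Every $q$ occurs, and $G_q$ is arithmetic only for $q=3,4,6$.

In 1937 Hecke \cite{H2} asked how far the theory of the zeros of $\zeta(s)$ carries over to Dirichlet series with such functional equations, and he studied their zeros on the critical line. The number of nontrivial zeros with $0<\I s\le T$ is asymptotic to $\pi^{-1}T\log T$; see Berndt \cite{Be}. Kaczorowski, Molteni, Perelli, Steuding and Wolfart \cite{KMPSW} determined which of Hecke's series belong to the Selberg class.

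Zeros off the line have been studied for congruence groups. Following an example of Conrey and Ghosh \cite{CG}, Booker and Thorne \cite{BT} proved the next result.

\begin{thrm}[Booker and Thorne]
If the normalized Dirichlet series of $f\in S_k(\Gamma_1(N))$ has no zeros in $\R s>1$, then $f$ is an eigenfunction of $T_p$ for all primes $p\nmid N$.
\end{thrm}

Lee \cite{Le} obtained asymptotic formulas $cT+o(T)$ for the zeros of Epstein zeta functions in strips to the right of $1/2$. Such zeros should form a negligible proportion of all zeros. Indeed, Bombieri and Hejhal \cite{BH} showed, under the Riemann hypothesis and a spacing hypothesis for the summands, that almost all zeros of a real linear combination of Euler products with a common functional equation lie on the line. These arguments start by decomposing the series into Euler products, and no such decomposition is available for a non-arithmetic group.

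We work in the following setting. Let $\Gamma\ni-I$ be a lattice in $G=SL_2(\mathbb R)$ with a cusp of width $\lambda$ at $\infty$. We say that $\Gamma$ \emph{has a modular embedding} if its entries are integers of a totally real number field and, for each real embedding $\iota$ of that field, there is a holomorphic map $F_\iota$ from the upper half-plane $\HH$ to the upper or lower half-plane with
$$
F_\iota(\gamma z)=\gamma^\iota F_\iota(z)\qquad(\gamma\in\Gamma).
$$
The groups $G_q$ have this property. Up to conjugation and finite index, so do all triangle groups with a cusp \cite{CW} and all Veech lattices \cite{Mo}. A \emph{cusp form} of real weight $k>0$ is a function \eqref{f} on $\HH$ for which $(\I z)^{k/2}|f(z)|$ is bounded and $\Gamma$-invariant. Thus any unitary multiplier system trivial at $\infty$ is allowed. The series $L(s)$ is then holomorphic in $\R s>1/2$.

\begin{thrm}\label{main}
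Let $\Gamma$ be non-arithmetic with a modular embedding, and let $f$ be a nonzero cusp form for $\Gamma$. There are $c,C>0$ such that, whenever $T\ge2$ and $C/\log T\le\varepsilon\le c$, the function $L(s)$ has at least $cT/\varepsilon$ zeros in the region
$$
\tfrac12+\varepsilon<\R s<\tfrac12+C\varepsilon,\qquad 0<\I s\le T.
$$
In particular, for $q\ne3,4,6$, each of the series of Hecke described above has a positive proportion of its zeros off the critical line.
\end{thrm}

For fixed $\sigma$ we also obtain an upper bound of the same order. Let $N(\sigma,T)$ count the zeros with $\R s>\sigma$ and $0<\I s\le T$.

\begin{thrm}\label{jensen}
Under the hypotheses of Theorem \ref{main}, the Jensen function
$$
\varphi(\sigma)=\lim_{T\to\infty}\frac1T\int_0^T\log|L(\sigma+it)|\,dt
$$
satisfies $\varphi(\sigma)=\frac12\log\frac1{\sigma-1/2}+O(1)$ as $\sigma\to1/2+$. For all but countably many $\sigma>1/2$ we have $N(\sigma,T)=c(\sigma)T+o(T)$, and $c(\sigma)\asymp(\sigma-1/2)^{-1}$ near $1/2$.
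\end{thrm}

The arithmetic input for both results is that distinct dilates of $a(n)$ are uncorrelated, with a power saving.

\begin{thrm}\label{corr}
Under the same hypotheses there are $B,\delta>0$ and an integer $w\ge1$ such that, for all integers $m,n\ge1$ and all $X\ge1$,
$$
\sum_{l\le X}a(ml)\overline{a(nl)}=\mathbf 1_{m=n}\,c_mX+O\big((mn)^BX^{1-\delta}\big).
$$
Here $c_m$ depends only on $\gcd(m,w)$, and $c_1>0$.
\end{thrm}

This is an effective statement about joinings of horocycles. Qualitative joining theorems were applied to bilinear sums by Bourgain, Sarnak and Ziegler \cite{BSZ}. Lindenstrauss, Mohammadi and Wang \cite{LMW} obtained polynomial rates for arithmetic lattices. Their statement for lattices with algebraic entries leaves aside points near orbits with Zariski dense stabilizers, and our orbits can be of that kind. We give a direct proof.

Theorem \ref{corr} is proved in \S3.1, Theorem \ref{main} in \S3.2, and Theorem \ref{jensen} in \S4. We do not compute the proportion in Theorem \ref{main}, and we do not treat lattices without a modular embedding.

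\section{Preliminaries}

Implied constants may depend on $\Gamma$ and $f$. The positive constants $B,C,\delta$ may change between occurrences.

We use the Rankin--Selberg estimate for general lattices and multipliers (see \cite{Se}). If $a(n),a'(n)$ are the coefficients of two cusp forms of weight $k$ for one lattice, then
\begin{equation}\label{RS}
\sum_{n\le X}a(n)\overline{a'(n)}=cX+O(X^{1-\delta}),
\end{equation}
with $c>0$ if the forms are equal and nonzero. Let $\chi$ be completely multiplicative, with the $\chi(p)$ independent and uniform on the unit circle. By \eqref{RS},
$$
L_\chi(s)=\sum a(n)\chi(n)n^{-s}
$$
is a random holomorphic function on $\R s>1/2$, and $\E|L_\chi(\sigma+it)|^2\asymp(\sigma-1/2)^{-1}$ for bounded $\sigma$. Its law is invariant under vertical translation.

\begin{lemma}\label{ms}
For bounded $\sigma>1/2$ and $T\ge1$, we have $\int_{-T}^T|L(\sigma+it)|^2dt\ll T/(\sigma-1/2)$.

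Fix a smooth $\omega$ with $0\le\omega\le1$, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. As $\theta\to0+$,
$$
\frac1{MT}\int_0^T\Big|L\Big(\frac12+it+\frac sM\Big)-\sum_n\frac{a(n)\,\omega(\theta\log n/M)}{n^{1/2+it+s/M}}\Big|^2dt\longrightarrow0,
$$
uniformly for $M,T\ge1$ and for $s$ in compact subsets of $\R s>0$.
\end{lemma}

\begin{proof}
For $s'=s+(k-1)/2$ and $|\vartheta|<\pi/2$,
$$
\int_0^\infty f(ire^{i\vartheta})r^{s'-1}dr=(2\pi/\lambda)^{-s'}e^{-i\vartheta s'}\Gamma(s')L(s).
$$
If $\vartheta=\pm(\pi/2-1/T)$, then $f(ire^{i\vartheta})\ll(r/T)^{-k/2}e^{-r/(CT)}$. Also $|e^{-i\vartheta s'}\Gamma(s')|\asymp T^{\R s'-1/2}$ for $\pm t\asymp T$. This gives the continuation to $\sigma>1/2$ with polynomial growth. Plancherel's formula and a dyadic summation give the first assertion.

Let $\alpha=\R s/2$. The function $e^{-(s-\alpha)v}(1-\omega(\theta v))$ tends to $0$ in the Schwartz space. Write it as $\int\psi_\theta(\tau)e^{-i\tau v}d\tau$. By analytic continuation from the region of absolute convergence, the difference in the second assertion equals $\int L(\frac12+it+\frac{\alpha+i\tau}M)\psi_\theta(\tau)d\tau$. Now apply Minkowski's inequality and the first assertion.
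\end{proof}

We shall need the weak Harnack inequality, a consequence of the Riesz decomposition. If $v\ge0$ is superharmonic on the double of a disc $\mathcal D$, then
\begin{equation}\label{harnack}
(\text{mean of }v^4)^{1/4}\ll\inf_{\mathcal D}v,
\end{equation}
where the mean is over $\mathcal D$ or over a diameter of $\mathcal D$.

For completeness we recall the modular embedding of $G_q$. A conjugate $\lambda^\iota$ has the form $\pm2\cos(\pi j/q)$ with $1\le j<q/2$. Map the triangle $-\lambda/2\le\R z\le0$, $|z|\ge1$ conformally onto the corresponding triangle for $|\lambda^\iota|$, matching the vertices. The new angles are integer multiples of the old ones, so the map extends to $\HH$ by reflection. Multiplying it by the sign of $\lambda^\iota$ gives $F_\iota$.

In general, the Schwarz--Pick lemma gives $\|\gamma^\iota\|\ll\|\gamma\|$, where $\|\cdot\|$ is the Frobenius norm. If every $F_\iota$ were a M\"obius map, all squared traces would be rational integers, and $\Gamma$ would be arithmetic by Takeuchi's criterion \cite{Tak}. We therefore fix $F=F_\iota$ which is not a M\"obius map, and put
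$$
j(z)=\frac{|F'(z)|\,\I z}{|\I F(z)|}\le1.
$$
This function is $\Gamma$-invariant. It is not constant, since a comparison of curvatures would then force $j=1$. Its stabilizer $\Gamma^*$ in $G$ is a proper closed subgroup containing $\Gamma$, and so is a lattice. The elements of $\Gamma^*$ fixing $\infty$ act as translations by the multiples of $\lambda/w$, for some integer $w\ge1$.

Put
$$
u_b=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\A_R=\begin{pmatrix}e^{-R/2}&0\\0&e^{R/2}\end{pmatrix},\quad
\mathsf N=\begin{pmatrix}0&1\\0&0\end{pmatrix},
$$
and let $\mathcal B(\rho)=\{g\in G:\|g-I\|\le\rho\}$ and $\hgt(x)=\min_{\gamma\in\Gamma}\|\gamma x\|$. A unit ball in $\HH$ contains $\gamma xi$ for $O(\hgt(x)^C)$ elements $\gamma$. The set $\{\hgt>Y\}\subset\Gamma\backslash G$ has volume $O(Y^{-1})$. For $X\in\mathfrak{sl}_2(\mathbb R)$, $0\le b\le1$ and $R\ge0$,
\begin{equation}\label{shear}
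\Ad(u_b\A_R)^{-1}X=e^Rp_X(b)\mathsf N+O(\|X\|).
\end{equation}
Here $p_X$ is a polynomial of degree at most $2$ and norm $\asymp\|X\|$. In particular, $|p_X(b)|\ge\eta\|X\|$ outside a set of measure $O(\eta^{1/2})$.

We also use the effective equidistribution of expanding horocycles, a standard consequence of exponential mixing (see \cite{KM,St}). For bounded Lipschitz $\Psi$ on $\Gamma\backslash G$ and an interval $\mathcal I\subset[0,1]$,
\begin{equation}\label{horo}
\frac1{|\mathcal I|}\int_{\mathcal I}\Psi(xu_b\A_R)\,db=\int_{\Gamma\backslash G}\Psi+O\Big(\|\Psi\|_{\rm Lip}\Big(\frac{\hgt(x)}{|\mathcal I|}\Big)^Ce^{-\delta R}\Big),
\end{equation}
where $\Gamma\backslash G$ has mass $1$.

Lift $f$ to the universal cover of $G$ by $\phi(g)=f(gi)(ci+d)^{-k}$, where $(c,d)$ is the bottom row of $g$. We may assume $|\phi|\le1$. By Cauchy's estimate $\phi$ is Lipschitz for a left invariant metric. Left translation by a lift of an element of $\Gamma$ multiplies $\phi$ by a constant of modulus $1$. Hence
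$$
\CC_R(x,x')=\Big|\int_0^1\phi(xu_b\A_R)\overline{\phi(x'u_b\A_R)}\,db\Big|
$$
depends only on $\Gamma x$ and $\Gamma x'$.

\begin{lemma}\label{basic}
For $R,S\ge0$ and any finite positive measure $\nu$ on $G$:
\begin{enumerate}
\item[(a)] $\CC_R(xg,x'g)=\CC_R(x,x')+O(\|g-I\|)$;
\item[(b)] $\CC_{R+S}(x,x')\le\int_0^1\CC_R(xu_b\A_S,x'u_b\A_S)\,db+O(e^{-S})$;
\item[(c)] $\big(\int\CC_R(x,x')\,d\nu(x')\big)^2\le\iint\CC_R(x',x'')\,d\nu(x')\,d\nu(x'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g$ near $I$, write $gu_b=u_{b'}p$ with $p$ lower triangular. The map $b\mapsto b'$ is within $O(\|g-I\|)$ of the identity in $C^1$, and $\A_R^{-1}p\A_R=I+O(\|g-I\|)$. This gives (a). Part (b) follows from $u_b\A_Su_{b'}\A_R=u_{b+e^{-S}b'}\A_{R+S}$. Part (c) is the Cauchy--Schwarz inequality in $L^2[0,1]$.
\end{proof}

Finally, we quote Tao's form of the Balog--Szemer\'edi--Gowers theorem \cite[\S5]{Tao}. Here $|\cdot|$ is Haar measure.

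\begin{lemma}\label{bsg}
Let $A\subset G$ be nonempty, open and precompact, and let $Q\ge2$. If $\|\mathbf 1_A*\mathbf 1_{A^{-1}}\|_2^2\ge|A|^3/Q$, there are a symmetric open set $\mathcal H$ and $g\in G$ such that $|A\cap g\mathcal H|\ge Q^{-C}|A|$ and $|\mathcal H^m|\le Q^{Cm}|A|$ for all $m\ge1$. The constant $C$ is absolute.
\end{lemma}

\section{Proof of Theorems \ref{main} and \ref{corr}}

\subsection{Correlations of the coefficients}

Call $g_0\in G$ \emph{admissible of height $H$} if $g_0\notin\Gamma^*$ and $g_0z=rz+\beta\lambda$, where $r>0$ and $\beta$ are rationals with numerators and denominators at most $H$ in absolute value. Put $\Lambda=\Gamma\cap g_0^{-1}\Gamma g_0$.

We first show that these groups have a uniform spectral gap. A gap of a similar kind for Kleinian groups is due to Solan \cite{So}. The last step of our proof is a drift argument in the manner of Eskin and Margulis \cite{EM}.

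\begin{lemma}\label{gap}
The bottom of the spectrum of $-\Delta$ on $L^2(\Lambda\backslash\HH)$ is bounded below by a positive constant independent of the admissible element $g_0$.
\end{lemma}

\begin{proof}
Let $F_0(z)=(F(g_0z)-\beta\lambda^\iota)/r$. Then $F_0(\gamma z)=\gamma^\iota F_0(z)$ for $\gamma\in\Lambda$. So
$$
v=\log\frac{|F-\overline{F_0}|^2}{4\,\I F\,\I F_0}=2\log\cosh\frac{d(F,F_0)}2
$$
is a smooth function on $\Lambda\backslash\HH$, and $|\nabla v|\le2$. We have
$$
\Delta v=j(z)^2+j(g_0z)^2+8(\I z)^2\,\R\frac{F'\overline{F_0'}}{(F-\overline{F_0})^2}\ge\big(j(z)-j(g_0z)\big)^2.
$$
For a real $\psi\in C_c^\infty(\Lambda\backslash\HH)$ of norm $1$, integration by parts gives
\begin{equation}\label{energy}
\int\big(j(z)-j(g_0z)\big)^2\psi^2\le4\|\nabla\psi\|_2.
\end{equation}

Suppose that $\|\nabla\psi\|_2\to0$ along a sequence of pairs $(g_0,\psi)$. Lift the probability measures with densities $\psi^2$ to $\Lambda\backslash G$, and push them to $(\Gamma^*\backslash G)^2$ by $x\mapsto(x,g_0x)$. The square root of each marginal density has Dirichlet energy at most $\|\nabla\psi\|_2^2$. By the Poincar\'e inequality on $\Gamma^*\backslash\HH$, both marginals tend to Haar measure.

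A subsequence therefore converges to a probability measure, which is invariant under the diagonal action of $G$. By \eqref{energy}, each $(x,x')$ in its support satisfies $j(xz)=j(x'z)$ for all $z$. Hence the limit is supported on the diagonal.

Now put $v_1(x,x')=\log\min(1,\inf\{\|h-I\|:x'=xh\})$. Since $g_0\notin\Gamma^*$, this gives a finite Lipschitz function on $\Lambda\backslash\HH$, with an absolute Lipschitz constant. Let $\mathcal A_S$ be the average over circles of radius $S$. The symmetry of $\mathcal A_S$ gives
$$
\int(\mathcal A_Sv_1-v_1)\psi^2\ll_S\|\nabla\psi\|_2\to0.
$$
On the other hand, $\mathcal A_Sv_1-v_1$ is bounded. On a punctured neighborhood of the diagonal it equals
$$
\int_{SO(2)}\log\frac{\|(\kappa\A_S)^{-1}(h-I)\kappa\A_S\|}{\|h-I\|}\,d\kappa\ge S-O(1).
$$
This neighborhood has measure tending to $1$, a contradiction for large fixed $S$.
\end{proof}

The bounds for spherical functions now give $\|\mathcal A_S\|\ll e^{-\eta S}$ on $L^2(\Lambda\backslash\HH)$, for a fixed $\eta>0$. The curve $b\mapsto xu_b\A_Si$, $0\le b\le1$, lies within $O(1)$ of the circle of radius $S$ about $xi$, and gives mass $O(e^{-S})$ to each unit ball. After thickening, it is dominated by a multiple of $\mathcal A_S$ applied to the indicator of a ball of bounded radius. Taking $L^2$ norms on $\Gamma\backslash\HH$ and on $\Lambda\backslash\HH$, we get
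\begin{align}
\mathrm{meas}\{b:\hgt(xu_b\A_S)>Y\}&\ll\hgt(x)^CY^{-1/2},\label{cusp}\\
\mathrm{meas}\{(b,b'):d(xu_b\A_Si,\Lambda xu_{b'}\A_Si)\le1\}&\ll\hgt(x)^Ce^{-2\eta S}.\label{coinc}
\end{align}

The next three lemmas bound $\CC_R(x,xh)$ for $h$ near $I$. They hold for any lattice. Throughout, $R$ is large. The first is close to an argument of Venkatesh \cite{Ve}.

\begin{lemma}\label{near}
There are $0<c_0<1/100$ and $\delta>0$ such that $\CC_R(x,xh)\ll e^{-\delta R}$ if $\hgt(x)\le e^{c_0R}$ and $e^{-(1-c_0)R}\le\|h-I\|\le e^{-(1-6c_0)R}$.
\end{lemma}

\begin{proof}
By \eqref{shear}, $hu_b\A_R=u_b\A_Ru_{z(b)}(I+O(e^{-R/2}))$, where $z(b)=e^Rp_{\log h}(b)$. We have $z,z'\ll e^{6c_0R}$, and $|z|\ge e^{c_0R/2}$ outside a set of measure $O(e^{-c_0R/4})$. Split $[0,1]$ into intervals of length about $e^{-7c_0R}$. On each, replace $z(b)$ by a constant $z$, at a cost $O(e^{-c_0R})$.

Apply \eqref{horo} to $\Psi(x)=\phi(x)\overline{\phi(xu_z)}$, whose Lipschitz norm is $O(1+z^2)$. The error is acceptable if $c_0$ is small. By the mean value property of holomorphic functions,
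$$
\Big|\int\Psi\Big|=\|\phi\|_2^2\,\cosh^{-k}\big(\tfrac12d(i,u_zi)\big)\ll(1+|z|)^{-k}.\qedhere
$$
\end{proof}

A \emph{tube} of radius $r$ is the set of $h$ near $I$ for which $\log h$ is within $r$ of a given affine line in $\mathfrak{sl}_2(\mathbb R)$. We next use the $L^2$ flattening method of Bourgain and Gamburd \cite{BG}. Iterated commutators, as in Zassenhaus's lemma, take the place of a product theorem.

\begin{lemma}\label{flat}
For each $\alpha>0$ there is $\delta>0$ with the following property. Let $\hgt(x)\le e^{c_0R/2}$ and $e^{-c_0R/2}\le\rho\le e^{-\alpha R}$. Let $\nu$ be a measure on $\mathcal B(\rho)$ of mass at most $1$, giving mass at most $e^{-\alpha R}$ to each tube of radius $\rho^{3/2}$. Then $\int\CC_R(x,xh)\,d\nu(h)\le e^{-\delta R}$ for large $R$.
\end{lemma}

\begin{proof}
Suppose not. We shall choose a large integer $J$ in terms of $\alpha$, and then a small $\delta$. Put
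$$
\psi(h)=\CC_R(x,xh),\quad r_1=e^{-(1-2c_0)R},\quad r_2=e^{-(1-5c_0)R},
$$
and let $\eta_0=e^{-\delta R}/2$ and $\eta_{j+1}=\eta_j^2/4$. Let $\mu_0$ be the restriction of $\nu$ to $\{\psi\ge\eta_0\}$. Let $\mu_{j+1}$ be the restriction of $\mu_j*\check\mu_j$ to $\{\psi\ge\eta_{j+1}\}$, where the check denotes inversion.

By Lemma \ref{basic}(a),(c), we have $\int\psi\,d\mu_j\ge\eta_j$ for $j\le J$. These measures live on $\mathcal B(O(\rho))$. Since $\log(hh'^{-1})=\log h-\log h'+O(\rho^2)$, they give mass at most $e^{-\alpha R}$ to tubes of radius $\rho^{3/2}/2$.

If $n$ points of $\{\psi\ge\eta_j\}$ near $I$ are $r_1$-separated and lie in a ball of radius $O(r_2)$, then Lemmas \ref{basic}(c) and \ref{near} give $\eta_j^2\le1/n+\eta_j^2/2$. Thus
\begin{equation}\label{cluster}
\text{in such a ball, $\{\psi\ge\eta_j\}$ is covered by $2\eta_j^{-2}$ balls of radius $r_1$.}
\end{equation}

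\emph{An approximate group.} Let $\varpi\ll r_1^{-3}$ be a continuous symmetric probability density supported in $\mathcal B(r_1)$, with $\varpi\gg r_1^{-3}$ on $\mathcal B(0.9r_1)$. Put $q_j=\mu_j*\varpi$. Then $q_{j+1}\ll q_j*\check q_j$, $\|q_0\|_2\ll e^{3R/2}$ and $\|q_J\|_2\gg\eta_J\ge e^{-R/2}$. So some $q=q_j$ with $j<J$ satisfies
$$
\|q*\check q\|_2\ge\|q\|_2/Q,\qquad Q\asymp e^{2R/J}.
$$
Let $A=\{\|q\|_2^2/(100Q^2)<q<10Q\|q\|_2^2\}$. The part of $q$ above this range has $L^1$ norm at most $1/(10Q)$. The part below it has $L^2$ norm at most $\|q\|_2/(10Q)$. Young's inequality gives
$$
\|\mathbf 1_A*\mathbf 1_{A^{-1}}\|_2^2\gg Q^{-6}\|q\|_2^{-6},\qquad Q^{-2}\ll|A|\,\|q\|_2^2\ll Q^2.
$$
Apply Lemma \ref{bsg} with a fixed power of $Q$, and put $A'=A\cap g\mathcal H$. Then $\int_{A'}q\ge Q^{-C}$. Hence, for each $Y\ne0$ in $\mathfrak{sl}_2(\mathbb R)$, the set $\log A'$ contains at least $n_0=Q^{-C}e^{\alpha R}$ points which are $\rho^{3/2}/4$-separated modulo $\mathbb RY$.

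\emph{Commutators.} For $h=\exp Y\in\mathcal B(O(\rho))$, $g_1,g_2\in A'$ and $b=g_1^{-1}g_2\in\mathcal H^2$,
$$
bhb^{-1}h^{-1}=I+[\log g_2-\log g_1,Y]+O(\rho^2\|Y\|).
$$
In $\mathfrak{sl}_2(\mathbb R)$ we have $\|[X,Y]\|\asymp\|Y\|\,\mathrm{dist}(X,\mathbb RY)$. Fixing $g_1$ and varying $g_2$, we obtain at least $n_0$ commutators within $O(\rho\|Y\|)$ of $I$, at mutual distances $\gg\rho^{3/2}\|Y\|$. One of them is at distance $\gg\rho^{3/2}\|Y\|$ from $I$.

Start with $h\in\mathcal H^2$ such that $\rho^{3/2}\ll\|h-I\|\ll\rho$, and replace it repeatedly by such a commutator. After $O_\alpha(1)$ steps we reach $\rho^{3/2}r_2\ll\|h-I\|\le r_2$. One more step gives at least $n_0$ elements $h_i\in\mathcal H^m\cap\mathcal B(r_2)$, with $m=O_\alpha(1)$, at mutual distances $\gg\rho^3r_2\ge e^{c_0R}r_1$.

The set $A'$ lies within $O(r_1)$ of $\{\psi\ge\eta_j\}$. Divide it into cubes of side $r_2$ in logarithmic coordinates. In each cube keep only the heaviest of the balls supplied by \eqref{cluster}, enlarged by a constant factor, and then pass to a well separated family of cubes. We get $A''\subset A'$ with $|A''|\gg\eta_j^2|A'|$, any two of whose points are at distance $O(r_1)$ or at least $10r_2$. The sets $A''h_i$ are disjoint and lie in $g\mathcal H^{m+1}$. Therefore
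$$
e^{\alpha R}\eta_J^2\ll Q^{O_\alpha(1)}.
$$
This is false if $J$ is large and $\delta$ is then small.
\end{proof}

\begin{lemma}\label{medium}
For each $\epsilon>0$ there is $\delta>0$ such that $\CC_R(x,xh)\ll e^{-\delta R}$ if $\hgt(x)\le e^{\delta R}$ and $e^{-c_0R/2}\le\|h-I\|\le e^{-\epsilon R}$.
\end{lemma}

\begin{proof}
Write $\|h-I\|=e^{-2S}$ and $R'=R-S$, and let $Y=e^{\beta R}$ with $\beta$ small. Cover $\{\hgt\le Y\}$ by $Y^{O(1)}$ sets $\Gamma x_i\mathcal B(1/Y)$ with $\|x_i\|\le Y$. Apply Lemma \ref{basic}(b). Discard those $b$ for which $\hgt(xu_b\A_S)>Y$ or $|p_{\log h}(b)|<e^{-2.1S}$. Their measure is $O(\hgt(x)^CY^{-1/2}+e^{-S/20})$.

For each remaining $b$, choose $i$ and $\gamma\in\Gamma$ with $xu_b\A_S\in\gamma x_i\mathcal B(1/Y)$, and put $g=x^{-1}\gamma x_i$. By Lemma \ref{basic}(a), the integrand is
$$
\CC_{R'}(x_i,x_ig^{-1}hg)+O(1/Y).
$$
Let $\nu_i$ be the image under $b\mapsto g^{-1}hg$ of Lebesgue measure on the set of $b$ assigned to $i$. It is supported in $\mathcal B(\rho)$ with $\rho=Ce^{-S}$.

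Write $g=\kappa'\A_{S'}\kappa$, with $\kappa,\kappa'\in SO(2)$ and $S'=S+O(1)$. Then
$$
\log(g^{-1}hg)=z\,\Ad(\kappa^{-1})\mathsf N+O(e^{-2S}),\qquad|z|\gg e^{-1.1S}.
$$
If $g^{-1}hg$ lies in a given tube of radius $\rho^{3/2}$, then $\Ad(\kappa^{-1})\mathsf N$ is within $O(e^{-0.4S})$ of a fixed plane through $0$. The vectors $\Ad(\kappa^{-1})\mathsf N$ form a circle spanning $\mathfrak{sl}_2(\mathbb R)$. So $\kappa$ lies in $O(1)$ arcs of length $O(e^{-0.2S})$.

This confines the image of $\sqrt{-1}$ under $g^{-1}=x_i^{-1}\gamma^{-1}x$ to $O(e^{0.8S})$ unit balls. There are thus $O(\hgt(x)^Ce^{0.8S})$ possible $\gamma$, and each comes from a set of $b$ of measure $O(e^{-S})$. The tube has $\nu_i$-mass at most $e^{-S/10}$.

Lemma \ref{flat} with $\alpha=\epsilon/20$ bounds the sum over $i$ by $Y^{O(1)}e^{-\delta_1R'}$, where $\delta_1$ depends only on $\epsilon$. Choose $\beta$ small in terms of $\delta_1$, and then $\delta$ small in terms of $\beta$.
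\end{proof}

\begin{prop}\label{join}
Let $g_0$ be admissible of height $H$. If $\|x\|\ll H$ and $|\xi|\le e^{-R/2}$, then $\CC_R(x,u_\xi g_0x)\ll H^Be^{-\delta R}$.
\end{prop}

\begin{proof}
Let $S=\theta R$, $R'=R-S$, $Y=e^{\beta S}$ and $Y'=e^{\beta'S}$, with small constants $\theta,\beta,\beta'$ chosen in that order. We may assume $H\le e^S$. Cover $\{\hgt\le Y'\}$ by $Y^{O(1)}$ sets $\Gamma x_i\mathcal B(1/Y)$ with $\|x_i\|\le Y'$. By \eqref{cusp}, outside a set of $b$ of measure $O(H^CY'^{-1/2})$ we can write
$$
xu_b\A_S\in\gamma x_i\mathcal B(1/Y),\qquad u_\xi g_0xu_b\A_S\in\gamma'x_j\mathcal B(1/Y),
$$
with $\|\gamma\|,\|\gamma'\|\le e^{CS}$. The integrand in Lemma \ref{basic}(b) is then $\CC_{R'}(x_i,y_b)+O(1/Y)$, where
$$
y_b=\gamma'^{-1}u_\xi g_0\gamma x_i\in x_j\mathcal B(O(1/Y)).
$$

For each pair $(i,j)$ apply Lemma \ref{basic}(c). Two parameters $b_1,b_2$ belonging to this pair give
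$$
y_{b_1}^{-1}y_{b_2}=x_i^{-1}\Xi x_i+O(e^{CS-R/2}),\qquad\Xi=\gamma_1^{-1}g_0^{-1}\gamma_1'\gamma_2'^{-1}g_0\gamma_2.
$$
If $\Xi=I$, then $\gamma_1\gamma_2^{-1}\in\Lambda$, and $(b_1,b_2)$ is counted in \eqref{coinc}.

Suppose $\Xi\ne I$. The entries of $\Xi$ lie in a fixed number field, and their denominators and conjugates are at most $e^{CS}$. Taking the norm of a nonzero entry of $\Xi-I$, we obtain, for small $\theta$,
$$
e^{-C'S}\le\|y_{b_1}^{-1}y_{b_2}-I\|\ll1/Y,
$$
with $C'$ independent of $\theta,\beta,\beta'$. Choose $\theta$ so that $C'S\le c_0R'/2$. If $\beta'$ is small in terms of $\beta$, Lemma \ref{medium} gives $\CC_{R'}(y_{b_1},y_{b_2})\ll e^{-2\delta_2R}$, where $\delta_2=\delta_2(\beta)>0$. Altogether,
$$
\CC_R(x,u_\xi g_0x)\ll H^CY'^{-1/2}+Y^{-1}+H^CY^{O(1)}e^{-\eta S}+e^{-\delta_2R}.
$$
This suffices when $\beta$ is small in terms of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{corr}]
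First let $m,n$ be coprime, let $\beta$ be rational, and suppose that $g_0z=(mz+\beta\lambda)/n$ is admissible of height $H$. Take $y=e^{-R}=\lambda/(4\pi mX)$, and average $y^kf(z)\overline{f(g_0z+\xi)}$ over $z=b+iy$, $0\le b\le n\lambda$. By Parseval's identity and Proposition \ref{join},
$$
\sum_la(ml)\overline{a(nl)}\,e(-\beta l)\Big(\frac lX\Big)^{k-1}e^{-l/X}e\Big(\frac{\tau l}X\Big)\ll H^BX^{1-\delta}\qquad(|\tau|\le X^{1/4}).
$$
For other $\tau$, and for $X\le H^C$, we use the bound $O(H^CX)$ from \eqref{RS}.

Smooth the indicator of $[1,2]$ at the scale $X^{-\delta'}$, with $\delta'$ small. Divide it by $v^{k-1}e^{-v}$ and apply Fourier inversion in $v=l/X$. By \eqref{RS} and Cauchy's inequality, the smoothing costs $O(H^CX^{1-\delta'})$. A dyadic summation yields
\begin{equation}\label{twist}
\sum_{l\le X}a(ml)\overline{a(nl)}\,e(-\beta l)\ll H^BX^{1-\delta}.
\end{equation}

For general $m,n$, remove the common factor $d$ and detect divisibility by $d$ by averaging over $\beta\in d^{-1}\mathbb Z/\mathbb Z$. Then \eqref{twist} applies unless $m=n$ and $\beta\in w^{-1}\mathbb Z$. In those cases $f(z)$ and $f(z+\beta\lambda)$ are cusp forms for a common lattice, and \eqref{RS} gives the main term.
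\end{proof}

\subsection{Zeros near the critical line}

We condition on the small primes, as in Harper's work on random multiplicative functions \cite{Ha}. In our situation the conditional variance is nearly constant.

Fix $0<\theta\le1/2$ and a smooth $W$ on $[0,\infty)$ with $|W(v)|+|W'(v)|\ll e^{-v}$. For large $M$, put
$$
P=\frac1{\sqrt M}\sum_n\frac{a(n)\chi(n)}{\sqrt n}\,W\Big(\frac{\log n}M\Big).
$$
Let $D=e^{\delta_0\theta M}$, with $\delta_0$ small in terms of the constants in Theorem \ref{corr}. Let $2\le U\le\sqrt M$ and $y=D^{1/U}$. Write $n=dm$, where the prime factors of $d$ are at most $y$ and those of $m$ exceed $y$. Let $P^\flat$ be the part of $P$ with
$$
d\le D,\qquad e^{\theta M}<m\le e^{M/\theta}.
$$
We write $\E_y$ for the expectation conditional on the $\chi(p)$ with $p\le y$.

\begin{lemma}\label{sieve}
\begin{enumerate}
\item[(a)] The part of $P$ with $n>e^{\theta M}$ and $d>D$ has mean square $O_A(U^{-A})$ for every $A$.
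\item[(b)] For every $\chi$, we have $\E_y|P^\flat|^2=\E|P^\flat|^2+O(e^{-U})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $A$ is an integer and $U\ge A$. For $X\ge e^{\theta M}$ and $r\le D$, Theorem \ref{corr} gives $\sum_{n\le X,\,r\mid n}|a(n)|^2\ll X/r$. So the $n$ divisible by some $p^i>y$ with $p\le y$ contribute $O(Xy^{-1/2})$ to $\sum_{n\le X}|a(n)|^2$. For the other $n$ we have $\log d=\sum_{p^i\mid n,\,p^i\le y}\log p$, and
$$
\sum_{n\le X}|a(n)|^2\Big(\sum_{p^i\mid n,\ p^i\le y}\log p\Big)^A
\ll X\sum_{p_1^{i_1},\dots,p_A^{i_A}\le y}\frac{\log p_1\cdots\log p_A}{[p_1^{i_1},\dots,p_A^{i_A}]}\ll_AX(\log y)^A.
$$
Markov's inequality and partial summation give (a).

(b) We have
$$
\E_y|P^\flat|^2=\frac1M\sum_m\frac1m\Big|\sum_d\frac{a(dm)\chi(d)}{\sqrt d}W\Big(\frac{\log dm}M\Big)\Big|^2.
$$
The summand is defined and nonnegative for all integers $m$ in the range. Detect $(m,w)=1$ by the M\"obius function. For the other primes up to $y$, use the upper and lower sieve weights $\mu_r^\pm$ of level $D$ from the fundamental lemma \cite[Lemma 6.3]{IK}. They satisfy $|\mu_r^\pm|\le1$ and
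$$
\sum_r\frac{\mu_r^\pm}r=\big(1+O(e^{-U})\big)\prod_{p\le y,\ p\nmid w}\Big(1-\frac1p\Big).
$$
Expand the square and apply Theorem \ref{corr}. Up to $O(D^Ce^{-\delta\theta M})$, the resulting upper and lower bounds are
$$
\sum_d\frac1d\int_\theta^{1/\theta}\Big|W\Big(v+\frac{\log d}M\Big)\Big|^2dv\ \sum_{r_0\mid w}\frac{\mu(r_0)c_{dr_0}}{r_0}\ \sum_r\frac{\mu_r^\pm}r.
$$
These do not depend on $\chi$. They differ by $O(e^{-U})$, since $\sum_d1/d\le\prod_{p\le y}(1-1/p)^{-1}$.
\end{proof}

\begin{prop}\label{small}
Let $P=M^{-1/2}L_\chi(1/2+1/M)$. Then $\E\log^2|P|\ll1$ as $M\to\infty$.
\end{prop}

\begin{proof}
Since $\E|P|^2\ll1$, only $\ell=\log^+(1/|P|)$ needs attention. Take $W(v)=e^{-v}$ and $\theta=1/2$, and put $V=\E_y|P|^2$. Discarding the $m$ outside $(e^{M/2},e^{2M}]$ only decreases $V$. By \eqref{RS} and Lemma \ref{sieve}(a), $\E|P^\flat|^2\gg1$ for large $U$. Both parts of that lemma and Markov's inequality then give a constant $c>0$ with
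\begin{equation}\label{V}
\mathbb P(V<c)\ll_AU^{-A}.
\end{equation}

For $p>y$ take further independent variables $\vartheta(p)$, uniform on $[0,2\pi]$. Put $\vartheta(p)=0$ for $p\le y$, and extend $\vartheta$ completely additively. Define
$$
\Psi(\tau)=\frac1{\sqrt M}\sum_n\frac{a(n)\chi(n)e^{i\tau\vartheta(n)}}{n^{1/2+1/M}}.
$$
For real $\tau$, conditionally on the small primes, $\Psi(\tau)$ and $\Psi(\tau+1)$ are independent copies of $P$. Hence
\begin{equation}\label{copies}
\E(\ell^4V)=\E\int_0^1\Big(\log^+\frac1{|\Psi(\tau)|}\Big)^4|\Psi(\tau+1)|^2d\tau.
\end{equation}

Put $\varrho=\log y/(8\pi M)\asymp1/U$. Since $0\le\vartheta(n)\le2\pi\log n/\log y$, the function $\Psi$ is almost surely holomorphic in $\I\tau>-2\varrho$, with $\E|\Psi(\tau)|^2\ll1$. Let $m_1$ be the maximum of $1+|\Psi|$ on the rectangle $|\R\tau|\le5$, $-\varrho\le\I\tau\le5$. By subharmonicity, $\E m_1^2\ll U^2$. Let $m_0=\max_{[1,2]}|\Psi|$.

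Any two points of $[0,2]$ are joined by a chain of $O(\log U)$ discs whose doubles lie in the rectangle, consecutive discs overlapping in a fixed proportion. Applying \eqref{harnack} along these chains gives
$$
\int_0^1\log^4\frac{m_1}{|\Psi(\tau)|}\,d\tau\ll U^C\log^4\frac{m_1}{m_0}.
$$
As $m_0^2\log^4(m_1/m_0)\ll m_1^2$, we deduce from \eqref{copies} that $\E(\ell^4V)\ll U^{C_1}$ for an absolute $C_1$. The same argument with no conditioning, and with $\varrho\asymp1/M$, gives $\E\ell^4\ll M^{C_1}$.

For large $x\le M^{C_1}$, take $U=x^{1/(2C_1)}$ and $A=6C_1$ in \eqref{V}. Then
$$
\mathbb P(\ell>x)\ll U^{-A}+U^{C_1}x^{-4}\ll x^{-3}.
$$
For $x>M^{C_1}$ the same bound follows from $\E\ell^4\ll M^{C_1}$.
\end{proof}

We now pass from the random series to $L$ itself. The laws involved need not be determined by their moments, so we compare a whole chain of conditional variances. For a related result on polynomials in Gaussian variables, see Kane \cite{Ka}.

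\begin{prop}\label{transfer}
Let $M,T\to\infty$ with $M=o(\log T)$, and let $t$ be uniform on $[0,T]$. Suppose that $M^{-1/2}L_\chi(1/2+s/M)$ converges in law as a holomorphic function on $\R s>0$. Then $M^{-1/2}L(1/2+it+s/M)$ converges to the same law.
\end{prop}

\begin{proof}
The mean square bounds give tightness. So it suffices to treat a fixed linear combination of values at finitely many points $s$. By Lemma \ref{ms} we may replace it by a polynomial $P$ as above, with $W$ supported in $[0,1/\theta]$, evaluated at $\chi(n)=n^{-it}$ or at random $\chi$. The error is small in mean square when $\theta$ is small.

The length of $P$ is $T^{o(1)}$. Hence each of its subsums has the same mean square in both settings, up to $o(1)$. The terms $n\le e^{2\theta M}$ have mean square $O(\theta)$. By Lemma \ref{sieve}(a), taking $U$ large and fixed, we may replace $P$ by $P^\flat$.

Each $m$ in $P^\flat$ has at most $d_0=O_{\theta,U}(1)$ prime factors, counted with multiplicity. Color the primes $p>y$ with $J$ colors, and delete those $m$ having two distinct prime factors of the same color. Averaging over colorings, we find one for which the deleted part has mean square $O(d_0^2/J)$. Fix a large $J$, and let $Z$ be the remaining polynomial. It is enough to show that $Z$ has the same subsequential limit laws in both settings.

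Let $V_j$ be the expectation of $|Z|^2$ conditional on the primes up to $y$ and those of the first $j$ colors. Then $V_J=|Z|^2$. By Lemma \ref{sieve}(b), $V_0\le\E_y|P^\flat|^2\ll1$ for every $\chi$. As a function of the primes of color $j$,
$$
V_j=\Big\|v_0+\sum_{i\le d_0}\sum_p\chi(p)^iv_{p,i}\Big\|^2,
$$
with Hilbert space vectors whose squared norms sum to $V_{j-1}$. Khintchine's inequality bounds the mean of $V_j^r$ over these primes by
\begin{equation}\label{khin}
(Cd_0r)^rV_{j-1}^r\qquad(r\ge1).
\end{equation}

In particular, each mixed moment of $(V_0,\dots,V_J,Z,\overline Z)$ is bounded in the random setting. Each fixed monomial in these variables is a sum of terms $\chi(n)\overline{\chi(n')}$ with $n,n'\le e^{O(M)}$, and its coefficients have total size $e^{O(M)}$. Its two means therefore differ by $O(e^{O(M)}/T)=o(1)$. Along a subsequence we obtain joint limit laws $\pi_1$, from $t$, and $\pi_2$, from $\chi$, with equal moments.

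We claim that, for $0\le j\le J+1$ and continuous compactly supported $\psi_i\ge0$, the measures $\psi\pi_1$ and $\psi\pi_2$ have equal moments, where $\psi=\prod_{i<j}\psi_i(V_i)$. This holds for $j=0$. Assume it for some $j\le J$. By \eqref{khin}, or by the boundedness of $V_0$, we have $\int V_j^r\psi\,d\pi_2\le(C_\psi r)^r$. The same then holds for $\pi_1$.

For any polynomial $Q$, the image of the signed measure $Q\psi(\pi_1-\pi_2)$ under $V_j$ thus has exponential tails and vanishing moments. It is therefore zero, which proves the claim for $j+1$. When $j=J+1$, the weighted measures have compact support, so they are equal. Hence $\pi_1=\pi_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal F$ be any subsequential limit in law of $M^{-1/2}L_\chi(1/2+s/M)$ as $M\to\infty$. Its law is invariant under vertical translation. Proposition \ref{small}, with $M/\sigma$ in place of $M$, shows that $\mathcal F$ is almost surely not identically zero and that
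$$
\E\log^2\big(\sigma^{1/2}|\mathcal F(\sigma)|\big)\ll1\qquad(\sigma>0).
$$
Thus $\E\log|\mathcal F(\sigma)|=-\frac12\log\sigma+O(1)$, uniformly in $\mathcal F$. This function cannot be linear on $(1,C_0)$ if $C_0$ is a large constant.

If $\mathcal F$ almost surely had no zeros in $1<\R s<C_0$, the mean value property would make it linear there. Consequently, with positive probability, $\mathcal F$ has an isolated zero in the rectangle
$$
\mathcal R=\{1<\R s<C_0,\ |\I s|<1\}.
$$

Suppose the theorem fails. Then there is a sequence with $M=1/\varepsilon\to\infty$ and $M=o(\log T)$, along which $L$ has $o(TM)$ zeros with
$$
1/M<\R s-1/2<C_0/M,\qquad0<\I s\le T.
$$
By tightness and Proposition \ref{transfer}, we may assume that $M^{-1/2}L(1/2+it+s/M)$ converges in law to some $\mathcal F$ as above. By Hurwitz's theorem, having an isolated zero in $\mathcal R$ is an open condition. It therefore holds on a set of $t\in[1,T-1]$ of measure $\gg T$. Each zero of $L$ accounts for a set of $t$ of measure at most $2/M$. So there are $\gg TM$ zeros, a contradiction.

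Taking $\varepsilon=C/\log T$ gives $\gg T\log T$ zeros off the line.
\end{proof}

\section{Zeros in a fixed half-plane}

We use the following case of Theorem 1 of Borchsenius and Jessen \cite{BJ}. See Lee \cite[Theorem 3.1]{Le} for the general statement and its application to Epstein zeta functions.

\begin{thrm}[Borchsenius and Jessen]\label{bj}
Let $L\not\equiv0$ be holomorphic in $\R s>1/2$. Suppose that nonzero Dirichlet polynomials $L_n$ converge to $L$ uniformly in some half-plane, and that for all $1/2<\alpha<\beta$,
$$
\lim_{n\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\int_\alpha^\beta|L-L_n|^2\,d\sigma\,dt=0.
$$
Then the Jensen function $\varphi$ of $L$ exists and is convex for $\sigma>1/2$. If it is differentiable at $\sigma_1<\sigma_2$, the number of zeros with $\sigma_1<\R s<\sigma_2$ and $0<\I s\le T$ is
$$
\frac T{2\pi}\big(\varphi'(\sigma_2)-\varphi'(\sigma_1)\big)+o(T).
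$$
\end{thrm}

\begin{proof}[Proof of Theorem \ref{jensen}]
Lemma \ref{ms} with $M=1$ supplies the hypotheses of Theorem \ref{bj}. Together with the Kronecker--Weyl theorem, it also shows that $L(\sigma+it)$ converges in law to $L_\chi(\sigma)$ for fixed $\sigma>1/2$.

On a vertical line far to the right we have $|L|\gg1$. Applying \eqref{harnack} along a bounded chain of discs starting on that line, we get
$$
\int_t^{t+1}\log^2|L(\sigma+i\tau)|\,d\tau\ll_\sigma1+\sup|L|^2.
$$
The supremum is over the translate by $it$ of a fixed compact subset of $\R s>1/2$. By Lemma \ref{ms} and subharmonicity, its mean over $t$ is bounded. So $\log|L(\sigma+it)|$ is uniformly integrable, and $\varphi(\sigma)=\E\log|L_\chi(\sigma)|$. Proposition \ref{small} now gives
$$
\varphi(1/2+\varepsilon)=\tfrac12\log(1/\varepsilon)+O(1).
$$

Let $a(n_0)$ be the first nonzero coefficient. Far to the right, $L$ has no zeros and $\varphi'=-\log n_0$. Hence, outside the countable set where $\varphi$ is not differentiable, $N(\sigma,T)=c(\sigma)T+o(T)$ with $2\pi c(\sigma)=-\varphi'(\sigma)-\log n_0$. By convexity, for any $C>1$,
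$$
\frac{\varphi(\frac12+\varepsilon)-\varphi(\frac12+C\varepsilon)}{(C-1)\varepsilon}\le-\varphi'\big(\tfrac12+\varepsilon\big)\le\frac{\varphi(\frac12+\frac\varepsilon2)-\varphi(\frac12+\varepsilon)}{\varepsilon/2}.
$$
The right side is $O(1/\varepsilon)$. For a large fixed $C$ and small $\varepsilon$, the left side is $\gg1/\varepsilon$. Thus $c(1/2+\varepsilon)\asymp1/\varepsilon$.
\end{proof}

\end{document}
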